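\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\Cl}{{\mathcal C}}
\newcommand{\av}{{\mathbf a}}

\begin{document}

\title{Mass Renormalization to All Orders\\ in Non-Relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an electron with spin in the Pauli-Fierz model, bound to a nucleus of charge $Z$, for small coupling $\alpha$ and fixed $Z\alpha$. We prove that the binding energy, expressed through the physical mass $m$, has an asymptotic expansion in powers of $\alpha$, and that every coefficient converges when the ultraviolet cut-off $\Lambda$ is removed. Hainzl and Seiringer proved this at first order and left the higher orders open. We also show that, order by order, the bare mass is asymptotically proportional to $m(m/\Lambda)^{\gamma(\alpha)}$, with $\gamma(\alpha)=16\alpha/3\pi+O(\alpha^2)$. In particular, the quadratic divergence of the mass that has been reported at order $\alpha^2$ does not occur.
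\end{abstract}

\section{Introduction}

The first explanation of the Lamb shift was non-relativistic. Bethe \cite{Be} subtracted from the self energy of a bound electron the part that is already contained in its observed mass, and the remainder depended only logarithmically on the ultraviolet (UV) cut-off $\Lambda$. The underlying Pauli-Fierz Hamiltonian is by now well understood at fixed cut-off. For instance, it has a ground state for all values of $\Lambda$ and of the coupling constant $\alpha$ \cite{BFS,GLL}. Much less is known about the limit $\Lambda\to\infty$.

Hainzl and Seiringer \cite{HS} considered an electron with spin in the field of a nucleus of charge $Z$, with $Z\alpha$ fixed and without the dipole approximation. They computed the binding energy and the physical mass to first order in $\alpha$. They then proved that the former, as a function of the latter, has a finite limit as $\Lambda\to\infty$. Whether this remains true beyond first order was left as an open problem.

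Several later papers go further at fixed $\Lambda$. The self energy was expanded to second order in \cite{CH}, the infrared behavior of the mass was analyzed in \cite{Ch}, and the binding energy with $Z$ fixed was studied in \cite{BV}. For spinless atoms the ground state energy is analytic in the coupling to the field \cite{HH}. Concerning the cut-off, non-rigorous renormalization group calculations are reported in \cite{Fr}, but the mathematical literature points against renormalizability. Without spin, Hiroshima and Spohn \cite{HSp} found a term $\alpha^2\sqrt\Lambda$ in the mass. Recently Futakuchi \cite{Fu} showed, again without spin, that at fixed $\alpha$ no bare mass produces a prescribed physical mass once $\Lambda$ is large, as anticipated by Lieb and Loss \cite{LL}. With spin, Hiroshima and Ito \cite{HI} obtained a term of size $\alpha^2\Lambda^2$.

We prove here that the model with spin is renormalizable to {\it all orders}. Let the bare mass $m_0$ be chosen, order by order, so that the physical mass equals $m$. Then the binding energy has an asymptotic expansion $\sum_n b_n(\Lambda)\alpha^n$, and every $b_n(\Lambda)$ converges as $\Lambda\to\infty$ (Theorem~\ref{main}). This holds for all values of $Z\alpha$, with the sharp cut-off of \cite{HS} and with no infrared cut-off. The divergence of the bare mass exponentiates: order by order,
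\[
\ln (m/m_0)=\gamma(\alpha)\ln(\Lambda/m)+c(\alpha)+o(1)
\]
(Theorem~\ref{mass}). This is the scaling behavior sought in \cite{HSp,HI}. It contradicts the $\Lambda^2$ asymptotics of \cite{HI}, on which we comment after Theorem~\ref{mass}.

As in \cite{HS}, the physical mass is read off from the expansion of the dispersion relation in $\alpha$, and the cut-off is removed in the coefficients. Our error terms grow polynomially in $\Lambda$. We do not construct the limit $\Lambda\to\infty$ at fixed $\alpha$.

The proof uses that the Pauli operator is a square. Following L\'evy-Leblond \cite{Le}, we replace the eigenvalue equation by a first order system, in which the cancellations between the terms $A^2$ and $\sigma\cdot B$ are automatic. Skeleton expansions and the differentiation of self energies go back to Dyson and Ward \cite{Dy,Wa}, and we use the dyadic form of Weinberg's power counting \cite{We,Ri}. The standard theorems do not apply, however, because an electron line can carry a large energy and a small momentum at the same time. Lemma~\ref{count} deals with this. A second ingredient is an inclusion-exclusion identity that lets us assume a wide gap in the photon energies. Passing from infrared finite coefficients to asymptotic expansions by means of approximate eigenvectors is an idea used in \cite{BHL}.

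Section~\ref{setting} fixes the notation. In Section~\ref{soft} we bound the perturbation series in the infrared, and in Section~\ref{exp} we show that it describes the true energies. Section~\ref{hard} treats photons of high energy. The cut-off is removed in Section~\ref{ren}, and Section~\ref{fixed} describes what remains open.

\section{Setting and Notation}\label{setting}

We use units with $\hbar=c=2m=1$, where $m$ is the physical mass. The Hamiltonian is
\begin{equation}\label{ham}
H=\frac1{2m_0}\Big[\sigma\cdot\big(p+\sqrt\alpha A(x)\big)\Big]^2+V(x)+H_f\ ,\qquad V(x)=-\frac{\beta Z}{|x|}\ ,
\end{equation}
on $L^2(\R^3;\C^2)\otimes\F$, with $\F$ the photon Fock space. Expanding the square gives the form used in \cite{HS}. The number $\beta Z>0$ stands for $Z\alpha$ and is fixed. The field energy and momentum are $H_f=d\Gamma(|k|)$ and $P_f=d\Gamma(k)$, and
\begin{equation}
A(x)=\frac1{2\pi}\sum_{\lambda=1,2}\int_{|k|\in S}\frac{\eps_\lambda(k)}{\sqrt{|k|}}\Big[a_\lambda(k)e^{ik\cdot x}+a^*_\lambda(k)e^{-ik\cdot x}\Big]d^3k
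\end{equation}
with $S=(0,\Lambda]$. We write $\E(V)$ for the ground state energy and $\E(0)-\E(V)$ for the binding energy. For $V=0$, the ground state energy at total momentum $P$ is $\E_P$, so that $\E(0)=\inf_P\E_P$.

In intermediate steps $S$ is a finite union of compact intervals in $(0,\infty)$, and we work in the Fock space $\F_S$ of the modes with $|k|\in S$. We also allow $V$ to be replaced by $V_T$, obtained by restricting its Fourier transform to the ball of large radius $T$. Then $\|V-V_T\|_2\le \text{const.}\,T^{-1/2}$, and $p^2+V_T$ has a simple radial ground state with a gap that is uniform in $T$. By Hardy's inequality, an operator whose kernel in momentum space is bounded by $|p-p'|^{-2}$ is bounded from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$.

Put $g=\sqrt\alpha$, $\nu=2m_0$ and $A=A(0)$. After conjugation with $e^{iP_f\cdot x}$,
\begin{equation}
H=\nu^{-1}\D^2+V+H_f\ ,\qquad \D=\sigma\cdot(p+P-P_f+gA)\ .
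\end{equation}
This formula covers two cases. In the {\it bound case} $P=0$, and $z_0$, $\phi_0$ denote the ground state energy and wave function of $p^2+V$. In the {\it free case} $p=0$ and $V=0$, the electron space is $\C^2$, and we put $z_0=P^2$, $\phi_0=1$.

The equation $H\psi=z\psi$ is equivalent to $\Lc(z)(\psi,\chi)=0$, where
\begin{equation}
\Lc(z)=\begin{pmatrix}V+H_f-z&\D\\ \D&-\nu\end{pmatrix}\ .
\end{equation}
This operator is linear in $A$. It is covariant under rotations and under the reflection that changes the signs of $p$, $P$, $k$, $A$ and $\chi$. Block indices $1,2$ refer to $\psi,\chi$, and we put
\[
\Gamma_0=\begin{pmatrix}1&0\\0&0\end{pmatrix}\ ,\qquad \Gamma_i=\begin{pmatrix}0&\sigma_i\\ \sigma_i&0\end{pmatrix}\quad (i=1,2,3)\ .
\]
We use the spaces $\X=H^1\oplus L^2$, $\X'=H^{-1}\oplus L^2$ and $\X_1=H^2\oplus H^1$. In the free case all three are $\C^4$.

An order $N$ is fixed throughout. Power series are formal and are considered up to order $g^{2N}$. Constants $C$ depend only on $N$ and $\beta Z$. Given a parameter $Q\geq2$, we write
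\[
X\lesssim Y
\]
if every coefficient of $X$ is bounded in norm by $CQ^CY$.

We shall eliminate states containing photons by a Schur complement. Its Neumann series is evaluated with the pull-through formula and Wick's theorem, which leads to {\it graphs}. A graph is a row of vertices, with consecutive vertices joined by electron lines. The photon legs of the vertices are paired by photon lines, each of which carries the measure
\[
\alpha\,(2\pi)^{-2}|k|^{-1}\big(\delta_{ij}-k_ik_j/|k|^2\big)\,d^3k\ ,\qquad |k|\in S\ .
\]
A photon line lies {\it over} the electron lines between its ends. An electron line $\ell$ carries minus the free resolvent $G$, with $P_f$ and $H_f$ replaced by their external values plus the sums of $k$ and of $|k|$ over the photons above $\ell$. The resulting value of $H_f$ is called $\Omega_\ell$. Only {\it irreducible} graphs occur, in which every electron line lies under a photon.

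Vertices may also have external legs. A {\it stretch} is a set of consecutive vertices. It is {\it closed} if it has no external leg and no photon line leaves it. A {\it skeleton} is an irreducible graph without closed proper stretches. The maximal closed proper stretches of an irreducible graph are disjoint, and removing them leaves a skeleton. Hence we may sum over skeletons only, provided $G$ is replaced by the {\it dressed line}
\[
\G=(G^{-1}+\Sigma)^{-1}\ ,
\]
where $\Sigma$ is the sum of all irreducible graphs without external legs. At order $\alpha^n$ the skeletons involve $\G$ only up to order $\alpha^{n-1}$.

\section{Soft Photons}\label{soft}

We need infrared bounds for a class of operators that contains $\Lc$. Put $\av=P-P_f+gA$ and $\eta=H_f-z$, and consider
\begin{equation}
F(z)=\sum_w F_w\, w(\av,\eta)\ .
\end{equation}
The sum runs over words $w$ in the non-commuting letters $\av_1,\av_2,\av_3,\eta$. Each $F_w$ is a series in $\alpha$ whose coefficients are operators from $\X$ to $\X'$. We call $F$ {\it admissible} if it has the symmetries of $\Lc$, if the constant terms of the $F_w$ are those of $\Lc$ with $\nu=1$, and if
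\begin{equation}\label{adm}
\sum_w (C_0Q)^{|w|}\|F_w\|\lesssim 1\ .
\end{equation}
Here $|w|$ is the length of $w$, the sum is taken order by order, and $C_0$ is a sufficiently large constant. In particular, $\Lc$ is admissible if $\nu=1+\sum_n\nu_n\alpha^n\lesssim1$.

\begin{thm}[{\bf Infrared Bounds}]\label{ir}
Let $F$ be admissible, $S\subset[e^{-Q},Q]$, and $P\in\C^3$ with $|P|\le 1/4$. There is exactly one series $z=z_0+\sum_{n\ge1} z_n\alpha^n$ for which $F(z)$ has a formal null vector. Its coefficients are holomorphic in $P$, and the following holds.
\begin{itemize}
\item[(a)] $z\lesssim1$. For every unit vector $u\in\C^2$ there are right and left null vectors $\lesssim1$ in $\X\otimes\F_S$ whose constant terms have first component $\phi_0u\otimes|0\rangle$. Their coefficients of $g^n$ contain at most $n$ photons.
\item[(b)] Removing the energies below $\tau$ from $S$ changes $z$ by $\lesssim\tau$.
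\end{itemize}
\end{thm}

\begin{proof}
Write $y=(K,\Omega)$ for the values of $(P_f,H_f)$. Only $|K|\le\Omega\le CQ$ occurs. The free line is the inverse of
\[
L(y)=\begin{pmatrix}V+\Omega-z_0&\sigma\cdot(p+P-K)\\ \sigma\cdot(p+P-K)&-1\end{pmatrix}\ .
\]
Let $\Pi$ project onto the vectors $(\phi_0u,0)$, and let $\bar\Pi=1-\Pi$. Eliminating the second component leaves $h=(p+P-K)^2+V-z_0+\Omega$. In the free case $|h|\ge\Omega/2$. In the bound case $h\ge\Omega$ and $h\geq p^2/2-CQ^2$. Moreover, $h\geq 1/C$ on the orthogonal complement of $\phi_0$; for small $\Omega$ this follows from the spectral gap. Thus, as maps from $\X'$ to $\X$,
\begin{equation}\label{free}
L(y)^{-1}\lesssim\Omega^{-1}\ ,\qquad (\bar\Pi L(y)\bar\Pi)^{-1}\lesssim1\ .
\end{equation}

Expanding the words in $gA$ produces vertices with $r\ge0$ photon legs. They are functions of the $r+1$ values of $y$ before, between and after the legs. By (\ref{adm}), they and their first derivatives are $\lesssim1$ as long as $z\lesssim1$.

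The Schur complement of $F(z)$ onto the vacuum is $L(0)+\Sigma(0)$. Let $f(y)$ be the Schur complement of $L(y)+\Sigma(y)$ onto the range of $\Pi$. By rotation and reflection symmetry, the $2\times2$ matrix $f(0)$ is a multiple of the identity. So a null vector exists if and only if $f(0)=0$. The constant term of $f(0)$ vanishes, and its $n$-th coefficient is $-z_n$ plus terms that involve only $z_1,\dots,z_{n-1}$. This determines $z$, holomorphically in $P$.

Now multiply each photon line with $|k|<\tau$ by $t\in[0,1]$, and let $\partial$ be any of $\partial_{K_i}$, $\partial_\Omega$ and $\tau^{-1}\partial_t$. We prove by induction on the order that
\begin{equation}\label{ind}
z,\ \partial z,\ \Sigma,\ \partial\Sigma\lesssim1\ ,\qquad \G\lesssim\Omega^{-1}\ ,\qquad\partial\G\lesssim\Omega^{-2}\ .
\end{equation}
The first four bounds imply the last two at the same order. Indeed, they give $\partial f\lesssim1$, hence $f(y)\lesssim\Omega$. The constant term of $f$ has the inverse $\Pi L^{-1}\Pi\lesssim\Omega^{-1}$. Therefore $f^{-1}\lesssim\Omega^{-1}$, and block inversion gives the bound on $\G$. Finally, $\partial\G=-\G\,\partial(L+\Sigma)\,\G$.

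Consider a skeleton with photons $k_i$, and let $k_{\min}=\min_i|k_i|$. For $s\geq k_{\min}$, suppose that $a$ electron lines have $\Omega_\ell\le s$ and that $b$ photons have $|k_i|\le s$. These lines cut the graph into $a+1$ stretches. If $a\ge1$, a photon leaves each stretch. It passes over one of the $a$ lines, so its energy is at most $s$. Thus $a+1\le2b$, and this also holds for $a=0$. Integrating against $ds/s$ from $k_{\min}$ to $CQ$ gives
\begin{equation}
\prod_\ell\Omega_\ell^{-1}\lesssim k_{\min}\prod_i|k_i|^{-2}\ .
\end{equation}
Since $\int_{|k|\in S}|k|^{-3}d^3k\le CQ$, the skeleton is $\lesssim1$, with a factor $k_{\min}$ to spare. A derivative on an electron line costs $1/\Omega_\ell\le1/k_{\min}$. A derivative on a photon line costs $1/\tau$ and forces $k_{\min}<\tau$. So the derivatives of the skeleton are $\lesssim1$ as well. This bounds the $n$-th coefficients of $\Sigma$ and $\partial\Sigma$, apart from the contribution of the term $-z_n\Gamma_0$. The equation $f(0)=0$ then bounds $z_n$ and $\partial z_n$. This proves (\ref{ind}), and integration over $t$ gives (b).

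The vacuum component of the null vector is $\lesssim1$ by (\ref{free}) and (\ref{ind}). The other components are obtained from it by graphs with a dressed line after every vertex, with some {\it open} photon lines running to the end of the graph, and with no closed stretch. Each line with $\Omega_\ell\le s$ terminates a stretch that begins after the previous such line, or at the first vertex. A photon of energy at most $s$ leaves this stretch. Hence $a\le b_{\rm open}+2b_{\rm other}$, and
\[
\prod_\ell\Omega_\ell^{-1}\lesssim\prod_{\rm open}|k_i|^{-1}\prod_{\rm other}|k_i|^{-2}\ .
\]
The wave function is therefore $\lesssim\prod_{\rm open}|k_i|^{-3/2}$, and its norm is $\lesssim1$. For the left null vector, apply this to the adjoint of $F(z)$.
\end{proof}

\section{Dispersion Relation and Binding Energy}\label{exp}

For $F=\Lc$, denote the series $z$ of Theorem~\ref{ir} by $E^V(S,\nu)$ in the bound case and by $E^P(S,\nu)$ in the free case. Its $n$-th coefficient is a polynomial of degree at most $n$ in $\nu_1,\dots,\nu_n$. The theorem allows complex $\nu_j$, so its bounds also hold for the coefficients of this polynomial. By Cauchy's estimate they hold for the derivatives at $P=0$, too.

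The physical mass equals $m=1/2$ if
\begin{equation}\label{cond}
E^P(S,\nu)-E^{P=0}(S,\nu)=P^2+O(|P|^4)\ .
\end{equation}
At order $\alpha^n$, the coefficient of $P^2$ on the left is $-\nu_n$ plus a polynomial in $\nu_1,\dots,\nu_{n-1}$. Thus (\ref{cond}) has a unique solution $\nu(S)$, and $\nu(S)\lesssim1$ if $S\subset[e^{-Q},Q]$. With $\nu=\nu(S)$, define
\begin{gather*}
E^{P=0}-E^V=\sum_{n\ge0}b_n(S)\alpha^n\ ,\qquad E^P-E^{P=0}=\sum_{n\geq0} d_n(P,S)\alpha^n\ ,\\ -\ln\nu(S)=\sum_{n\ge1}u_n(S)\alpha^n\ .
\end{gather*}
Every factor $\alpha$ comes with one photon line, and products of integrals are again integrals. This gives a property that will be essential:
\begin{equation}\label{poly}
\begin{array}{c}
b_n(S),\ d_n(P,S)\ \text{and}\ u_n(S)\ \text{are integrals over}\ |k_1|,\dots,|k_n|\in S\\
\text{of functions that do not depend on}\ S.
\end{array}
\end{equation}

Let $\Lambda\ge2$, $S=[\kappa,\Lambda]$ and $Q=\Lambda+\ln(1/\kappa)$. Summing Theorem~\ref{ir}(b) over dyadic values of $\kappa$, we see that all these coefficients converge as $\kappa\to0$, with an error at most $C\Lambda^C\kappa^{1/2}$. The limits are bounded by $C\Lambda^C$, and we denote them by $\nu_n(\Lambda)$, $b_n(\Lambda)$, $d_n(P,\Lambda)$ and $u_n(\Lambda)$.

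If $\Phi$ is a left null vector for $V$ and $\Psi$ a right null vector for $V_T$, then
\[
(E^V-E^{V_T})\langle\Phi|\Gamma_0\Psi\rangle=\langle\Phi|\Gamma_0(V-V_T)\Psi\rangle\ .
\]
Hence $E^V-E^{V_T}\lesssim T^{-1/2}$. We conclude that, for a large constant $C_1$ and $T\ge\Lambda^{C_1}$,
\begin{equation}\label{trunc}
\text{using } S=[1/T,\Lambda]\text{ and }V_T\text{ changes } b_n(\Lambda),\ d_n(P,\Lambda),\ u_n(\Lambda)\text{ by }O(1/\Lambda)\ .
\end{equation}

\begin{thm}[{\bf Asymptotic Expansion}]\label{asym}
Let $\Lambda\ge2$, $\alpha\le(C\Lambda^C)^{-1}$ and $2m_0=1+\sum_{n=1}^N\nu_n(\Lambda)\alpha^n$. Then, for real $|P|\le1/8$,
\begin{align}
\E_P-\E_0&=\frac{P^2}{2m}+\sum_{n=1}^Nd_n(P,\Lambda)\alpha^n+O(\Lambda^C\alpha^{N+1})\ ,\label{disp}\\
\E(0)-\E(V)&=\frac m2(\beta Z)^2+\sum_{n=1}^Nb_n(\Lambda)\alpha^n+O(\Lambda^C\alpha^{N+1})\ .\label{bind}
\end{align}
For $n\ge1$ we have $|d_n(P,\Lambda)|\le C\Lambda^C|P|^4$.
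\end{thm}

\begin{proof}
The last statement follows from (\ref{cond}) and Cauchy's estimate. Put $\kappa=\alpha^{2N+2}$. In this proof $H$ denotes the Hamiltonian on $\F_S$ with $S=[\kappa,\Lambda]$, in the bound or the free case, and $E$ is the bottom of its spectrum. Let $H^0$ be the same operator with $\alpha=0$ and $\nu=1$. The standard bound $\|a(f)\psi\|\le\||k|^{-1/2}f\|\,\|H_f^{1/2}\psi\|$ gives
\begin{equation}\label{form}
\pm(H-H^0)\le\eps(H^0+C)\ ,\qquad\eps=C\Lambda^C\sqrt\alpha\ ,
\end{equation}
and we may assume that $\eps$ is small.

{\it Step 1.} Let $H(K)$ be obtained from $H$ by replacing $P_f$ by $P_f+K$. We claim that
\begin{equation}\label{shift}
H(K)+|K|-E\ge|K|/2\ .
\end{equation}
In the bound case $H(K)$ is unitarily equivalent to $H$. In the free case, $E-P^2/\nu$ is concave in $P$. By (\ref{form}) it is $O(\eps)$ for $|P|\le1/2$, so it has Lipschitz constant $O(\eps)$ for $|P|\le3/8$. This proves (\ref{shift}) for $|K|\le1/4$. For larger $K$ use $H(K)\ge0$ and $E\le1/8$.

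By (\ref{shift}), adding the modes outside $S$ without coupling them does not lower $E$. Coupling the modes below $\kappa$ changes the energy by $O(\kappa^{1/2})$, since their contribution to $A$ is bounded by $C\kappa^{1/2}(H_f+1)^{1/2}$. It therefore suffices to expand $E$.

{\it Step 2.} Let $\varphi_j$ be unit vectors in the spectral subspaces of $H$ for $[E,E+1/j]$. The pull-through formula reads
\[
\big(H(k)+|k|-E\big)a_\lambda(k)\varphi_j=a_\lambda(k)(H-E)\varphi_j+R_\lambda(k)\varphi_j\ ,
\]
where $\|R_\lambda(k)\varphi_j\|\le Cg\Lambda|k|^{-1/2}$ because $\|\D\varphi_j\|\le C$. Also $\|H_f^{1/2}(H-E)\varphi_j\|\to0$. Using (\ref{shift}), we obtain
\[
\limsup_{j\to\infty}\,\langle\varphi_j|d\Gamma(1)|\varphi_j\rangle\le C\alpha\Lambda^2\ln(\Lambda/\kappa)\ .
\]
Moreover, $H^0-z_0\ge0$ has expectation $O(\eps)$ in $\varphi_j$ for large $j$, by (\ref{form}). In view of the gap of $p^2+V$, there is then a unit vector $u$ with $|\langle\varphi_j|\phi_0u\otimes0\rangle|\ge1/2$.

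{\it Step 3.} Apply Theorem~\ref{ir} with $N+2$ in place of $N$ and $Q=\Lambda+\ln(1/\kappa)$. Truncate the null vector $(\psi,\chi)$ belonging to $u$, and the series $z$, after order $g^{2N+3}$. Then $\Lc(z)(\psi,\chi)=(r_1,r_2)$ has norm at most $CQ^C\alpha^{N+2}$ in $\X'\otimes\F_S$, and it contains a bounded number of photons. Since $(H-z)\psi=r_1+\nu^{-1}\D r_2$ and $|\langle\varphi_j|\psi\rangle|\geq1/4$, pairing with $\varphi_j$ gives
\[
|E-z|\le CQ^C\alpha^{N+2}\le C\Lambda^C\alpha^{N+1}\ .
\]
The coefficients of $z$ differ from their limits as $\kappa\to0$ by at most $C\Lambda^C\alpha^{N+1}$. This proves (\ref{disp}), and also (\ref{bind}) with $\E_0$ in place of $\E(0)$.

Finally, (\ref{disp}) gives $\E_P\ge\E_0-C\Lambda^C\alpha^{N+1}$ for $|P|\le1/8$. For $|P|\ge1/8$ we have $H^0\ge1/64$, and so $\E_P>\E_0$ by (\ref{form}), which also holds without infrared cut-off. Hence $\E(0)=\E_0+O(\Lambda^C\alpha^{N+1})$.
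\end{proof}

\section{Hard Photons}\label{hard}

In this section the potential is $V=V_T$, and $S$ has a wide gap:
\begin{equation}\label{gap}
S=S_1\cup S_2\ ,\quad S_1\subset[1/T,Q]\ ,\quad S_2\subset[M,T]\ ,\quad Q\ge\ln T\ ,\quad M\ge CQ^C\ .
\end{equation}
The series $\nu\lesssim1$ may have any constant term in $[1/2,1]$. We show that the only effect of the photons in $S_2$, up to a small error, is to shift the energy and to change $\nu$.

Let $\av$ and $\eta$ refer to the photons in $S_1$, and let a superscript $(2)$ refer to those in $S_2$. For a series $\delta=O(\alpha)$, to be chosen shortly,
\[
\Lc(\delta+z)=\Lc_0\big(p-P_f^{(2)},H_f^{(2)}\big)+g\,\Gamma\cdot A^{(2)}-\delta\,\Gamma_0+W\ ,
\]
where
\[
\Lc_0(q,\Omega)=\begin{pmatrix}\Omega&\sigma\cdot q\\ \sigma\cdot q&-\nu\end{pmatrix}\ ,\qquad W=\Gamma\cdot\av+\Gamma_0(\eta+V)\ .
\]
We take the Schur complement onto the vacuum of $\F_{S_2}$ and expand it in $W$. The terms of $W$ give vertices with an external leg, which we call {\it insertions}. An insertion of $V$ transfers a momentum $\xi$, with a weight bounded by $C|\xi|^{-2}$ and supported in $|\xi|\le T$. All photon lines now have $|k|\in S_2$.

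The sum $\Sigma(q,\Omega)$ of the graphs without insertions includes the term $-\delta\Gamma_0$. By rotation symmetry the blocks of $\Sigma(0,\Omega)$ are scalars, and we choose $\delta$ so that $\Sigma_{11}(0,0)=0$. By reflection symmetry, $\Sigma_{11}$ and $\Sigma_{22}$ are even in $q$, while $\Sigma_{12}$ and $\Sigma_{21}$ are odd. Differentiating a sum of graphs with respect to $q_i$ or $\Omega$ adds an insertion $\Gamma_i$ or $\Gamma_0$, without transfer, in all possible places. This is Ward's identity.

An electron line $\ell$ has a momentum $q_\ell$ and an energy $\Omega_\ell\geq M$. With $\mu=(q^2+\Omega)^{1/2}$, the free line satisfies, block by block,
\begin{equation}\label{B}
G=\frac1{q^2+\nu\Omega}\begin{pmatrix}\nu&\sigma\cdot q\\ \sigma\cdot q&-\Omega\end{pmatrix}\lesssim B(q,\Omega):=\frac1\mu\begin{pmatrix}1/\mu&1\\1&1+\Omega/\mu\end{pmatrix}\ .
\end{equation}
Note that $\mu_\ell\ge\sqrt M$. If all entries were $O(1/\mu)$, the power counting would be that of a massless Dirac particle in a static random field. The factor $1+\Omega/\mu$ is unbounded, however, and has to be compensated.

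\begin{lem}\label{count}
Consider a skeleton with at most $N$ photon lines and external values $q\in\R^3$, $\Omega\ge0$. Let it have $n$ insertions, of which $n_0$ are of type $\Gamma_0$, and let $v$ of the latter carry fixed transfers $\xi_1,\dots,\xi_v$. Replace the electron lines by $B$, the photon lines by $|k|^{-1}d^3k$, and the blocks of the vertices by their norms. Let $I$ be the $(a,b)$ entry of the resulting integral, and put
\[
d=a+b-3+n_0\ ,\qquad \rho=n-1+\max(d,0)\ .
\]
Assume that $\rho\ge0$, and that $\Omega=0$ if $d=-1$. Then:
\begin{itemize}
\item[(a)] $I\le(C\ln T)^{n+C}M^{-\rho/2}$.
\item[(b)] If $v\le\rho$, this bound holds with the extra factor $\prod_{i=1}^v(1+|\xi_i|/\sqrt M)^{-1}$.
\item[(c)] Let $d\ge0$ and $2\le R\le\sqrt M$. For the part of $I$ where some line $\ell$ lies under a photon with $|k|\ge R\mu_\ell$, the bound (a) holds with the extra factor $1/R$.
\end{itemize}
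\end{lem}

\begin{proof}
Fix the block indices at both ends of every electron line. There are at most $C^{n+1}$ choices. Each line has a factor $1/\mu_\ell$. A $(11)$-line has the additional factor $1/\mu_\ell$, and a $(22)$-line has the additional factor $1+\Omega_\ell/\mu_\ell$.

{\it Step 1: Pairing.} Give each $(11)$-line the sign $-$. Give each $(22)$-line and each insertion $\Gamma_0$ the sign $+$. All other vertices exchange the indices $1$ and $2$, so the signs alternate from left to right. The first and last vertices are photon vertices. Comparing with the external indices $a$ and $b$, we find that the number of $(11)$-lines exceeds the number of $(22)$-lines by $d$.

Pair each $(22)$-line $\ell$ with the $(11)$-line $\ell'$ that carries the preceding sign. Let $k_\ell$ be the most energetic photon that lies over $\ell$ but not over $\ell'$, with $k_\ell=0$ if there is none. Then $\Omega_\ell\le\min(\Omega_\ell,\Omega_{\ell'})+N|k_\ell|$, and the minimum is at most $\mu_\ell\mu_{\ell'}$. Therefore
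\begin{equation}\label{pair}
\Big(1+\frac{\Omega_\ell}{\mu_\ell}\Big)\frac1{\mu_{\ell'}}\le C\Big(1+\frac{|k_\ell|}{\mu_\ell\sqrt M}\Big)\ .
\end{equation}

If the very first sign belongs to a $(22)$-line $\ell$, let $k_\ell$ be the most energetic photon over $\ell$, so that $\Omega_\ell\le\Omega+N|k_\ell|$. For $d\ge0$, pair $\ell$ with the first $(11)$-line that is still unpaired. Then (\ref{pair}) holds again. For $d=-1$ we leave $\ell$ unpaired, and its factor is at most $C(1+|k_\ell|/\mu_\ell)$ because $\Omega=0$.

Exactly $\max(d,0)$ of the $(11)$-lines remain unpaired. We call them {\it spare}. The $(11)$-line preceding any insertion $\Gamma_0$ other than the first one is spare.

{\it Step 2: Clusters.} Restrict each $\mu_\ell$ and each photon energy to a dyadic interval. Since $\mu_\ell\ge1$ varies by at most $CT$, there are at most $(C\ln T)^{n+C}$ choices. For $j\ge1$, call a line {\it $j$-hard} if $\mu_\ell\ge2^j$, respectively $|k|\ge2^j$. The {\it clusters} at scale $j$ are the connected components of the graph formed by all vertices and the $j$-hard lines.

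Build a spanning tree by adding lines in order of decreasing scale. The momenta of the remaining lines are integration variables, with Jacobian $1$. The number of these lines that are $j$-hard is the total number of loops of the clusters at scale $j$. The contribution of our region is therefore at most $C^{n+1}\prod_{j\ge1}2^{\theta_j}$, where
\[
\theta_j=\lambda_j+\sum_{\Cl}\big(3\,\#\{\text{loops of }\Cl\}-\#\{\text{lines of }\Cl\}-s_\Cl\big)\ .
\]
Here $s_\Cl$ is the number of spare lines in the cluster $\Cl$. The {\it loss} $\lambda_j$ is the number of $(22)$-lines with $\mu_\ell<2^j\le|k_\ell|$. For $d\ge0$, by (\ref{pair}), only those with $2^j\le|k_\ell|/\sqrt M$ need to be counted.

The $j$-hard electron lines join the vertices of $\Cl$ into $r_\Cl$ maximal stretches. Let $\Cl$ have $|\Cl|$ vertices, of which $n_\Cl$ are insertions and $e_\Cl$ are ends of photons that are not $j$-hard. Then $\Cl$ has $|\Cl|-r_\Cl$ electron lines and $(|\Cl|-n_\Cl-e_\Cl)/2$ photon lines. Hence
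\begin{equation}\label{deg}
3\,\#\{\text{loops}\}-\#\{\text{lines}\}=3-2r_\Cl-e_\Cl-n_\Cl\ .
\end{equation}

Next we claim that
\begin{equation}\label{loss}
\lambda_j\le\sum_\Cl(r_\Cl-1)\ .
\end{equation}
To a line $\ell$ counted in $\lambda_j$, assign the stretch that contains the left end of $k_\ell$. The photon $k_\ell$ is $j$-hard and passes over $\ell$, which is not $j$-hard. So this stretch is not the last one of its cluster. Now let $\ell_1$ and $\ell_2$ be two such lines, with $\ell_1$ to the left of $\ell_2$. The left end of $k_{\ell_2}$ lies between $\ell_2'$ and $\ell_2$, and hence to the right of $\ell_1$. Since $\ell_1$ is not $j$-hard, the two lines are assigned different stretches. This proves (\ref{loss}). Altogether,
\begin{equation}
\theta_j\le\sum_\Cl\theta(\Cl)\ ,\qquad\theta(\Cl)=2-r_\Cl-e_\Cl-n_\Cl-s_\Cl\ .
\end{equation}

{\it Step 3: Conclusion.} If $r_\Cl\ge2$ or $e_\Cl\ge1$, then $\theta(\Cl)\le-n_\Cl$. Otherwise $\Cl$ is a stretch that no photon leaves. If it is a proper stretch, it contains an insertion, since the graph is a skeleton. Then $\theta(\Cl)=1-n_\Cl-s_\Cl\le0$. If it is the whole graph, then $\theta(\Cl)=-\rho$. The last case occurs for all $2^j\le\sqrt M$, and (a) follows.

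For (b), call a transfer large if $|\xi_i|\ge2^{j+1}$. It suffices to show that $-\theta(\Cl)$ is at least the number of large transfers in $\Cl$. In view of the above, we need only consider a proper stretch that no photon leaves and in which all insertions carry large transfers. Suppose that $n_\Cl=1$. The two lines adjacent to $\Cl$ have momenta smaller than $2^j$, and these momenta differ by the transfer, which is impossible. If $n_\Cl\ge2$, there is a spare line between the first two insertions of $\Cl$, and so $\theta(\Cl)\le-n_\Cl$.

For (c), let $k_*$ be the most energetic photon that lies over a line with $R\mu_\ell\le|k_*|$. Consider the scales with $|k_*|/R<2^j\le|k_*|$. At each of them some cluster has $r_\Cl\ge2$. Also $\lambda_j=0$, since $\mu_\ell<2^j\le|k_\ell|/\sqrt M$ would imply $|k_\ell|\le|k_*|$ and hence $2^j\le|k_*|/R$. By (\ref{deg}), $\theta_j\le-1$ at these scales, all of which exceed $\sqrt M$. Subdividing each dyadic region according to which photon is $k_*$ only changes the constant. This gives the factor $1/R$.
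\end{proof}

\begin{lem}\label{dress}
For $\Omega\ge M$ the dressed line satisfies $\G\lesssim B$. For $\Omega\geq0$,
\begin{equation}\label{sig}
\Sigma_{11}\lesssim|q|+\Omega\ ,\qquad\Sigma_{12},\Sigma_{21}\lesssim|q|\ ,\qquad\Sigma_{22}\lesssim1\ .
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\G\lesssim B$ up to order $\alpha^{n-1}$. The quantities
\[
\partial_q\Sigma_{11}(q,0)\ ,\quad \partial_\Omega\Sigma_{11}\ ,\quad \partial_q\Sigma_{12}\ ,\quad \partial_q\Sigma_{21}\ ,\quad \Sigma_{22}
\]
are sums of skeletons with $\rho=0$. By Lemma~\ref{count} they are $\lesssim1$ up to order $\alpha^n$. Since $\Sigma_{11}(0,0)=0$ and $\Sigma_{12}(0,\Omega)=\Sigma_{21}(0,\Omega)=0$, integration gives (\ref{sig}) to that order.

Put $x=1/\mu$ and $x'=1+\Omega/\mu$, so that $xx'\le2$. Then
\[
B\,\Sigma\,B\lesssim\frac1\mu\begin{pmatrix}x&1\\1&x'\end{pmatrix}\begin{pmatrix}x'&1\\1&x\end{pmatrix}\begin{pmatrix}x&1\\1&x'\end{pmatrix}\le CB\ .
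\]
The identity $\G=G-G\Sigma\G$ now gives $\G\lesssim B$ up to order $\alpha^n$.
\end{proof}

Define scalar series $Z_1,Z_2,Z_2',Z_3=1+O(\alpha)$, all $\lesssim1$, by the following values at $(q,\Omega)=(0,0)$:
\[
\partial_\Omega\Sigma_{11}=Z_1-1\ ,\quad\partial_{q_i}\Sigma_{12}=(Z_2-1)\sigma_i\ ,\quad\partial_{q_i}\Sigma_{21}=(Z_2'-1)\sigma_i\ ,\quad\Sigma_{22}=\nu(1-Z_3)\ .
\]

\begin{lem}\label{local}
The Schur complement of $\Lc(\delta+z)$ onto the vacuum of $\F_{S_2}$ is $F(z)=F_{\rm loc}(z)+\sum_w\Rc_w\,w(\av,\eta)$, where
\begin{equation}
F_{\rm loc}=\begin{pmatrix}Z_1(V+\eta)&Z_2\,\sigma\cdot(p+\av)\\ Z_2'\,\sigma\cdot(p+\av)&-\nu Z_3\end{pmatrix}
\end{equation}
and
\begin{equation}\label{rem}
\sum_w(C_0Q)^{|w|}\|\Rc_w\|_{\X\to\X'}\lesssim1\ ,\qquad\sum_w(C_0Q)^{|w|}\|\Rc_w\|_{\X_1\to\X'}\lesssim M^{-1/2}\ .
\end{equation}
\end{lem}

\begin{proof}
On states with a bounded number of photons, $\av$ and $\eta$ have norm at most $CQ$. Since $\Omega_\ell\geq M$ on all lines, the expansion in $W$ converges. It gives $\Lc_0(p,0)+W+\Sigma(p,0)$ plus the skeletons with insertions, taken at $q=p$ and $\Omega=0$.

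Call a term with $n$ insertions {\it small} if its norm from $\X$ to $\X'$ is at most $(CQ^C)^{n+1}M^{-\max(1,n-1)/2}$. There are at most $C^{n+1}$ terms with $n$ insertions. By (\ref{gap}), the small terms therefore contribute $\lesssim M^{-1/2}$ to both sums in (\ref{rem}).

{\it Terms without $V$.} These are multiplication operators in $p$. By Lemma~\ref{count}(a) they are small if $\rho\ge1$. The terms with $\rho=0$ are $\Sigma_{22}$, one insertion of $\av$ in the blocks $11$, $12$, $21$, and one insertion of $\eta$ in the block $11$. Their $p$-derivatives have $\rho=1$. So they differ from their values at $p=0$ by $\lesssim\min(1,|p|/\sqrt M)$.

Similarly, the terms $\Sigma_{11}$, $\Sigma_{12}$ and $\Sigma_{21}$, which have $\rho=-1$, differ from their first order Taylor polynomials by $\lesssim|p|\min(1,|p|/\sqrt M)$. All these differences satisfy (\ref{rem}). By Ward's identity and the reflection symmetry, the subtracted terms together with $\Lc_0(p,0)+W$ make up $F_{\rm loc}$, except for the term $(Z_1-1)\Gamma_0V$.

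{\it Terms with $v\ge1$ insertions of $V$.} Here $n_0\geq v$. We have $v\le\rho$, except for a single insertion in the block $11$. Leaving this case aside for the moment, we use Lemma~\ref{count}(b) and
\[
\int_{|\xi|\le T}|\xi|^{-2}\big(1+|\xi|/\sqrt M\big)^{-1}d^3\xi\le C\sqrt M\,\ln T\ .
\]
In the block $22$ we integrate over all transfers. The norm on $L^2$ is then at most $(CQ^C)^{n+1}M^{-(\rho-v)/2}$, and $\rho-v\ge n$.

In the other blocks we integrate over all transfers but one. The kernel is bounded by the convolution of $|\xi|^{-2}$ with a measure of mass at most $(CQ^C)^{n+1}M^{-(\rho-v+1)/2}$. Here $\rho-v+1\ge\max(1,n-1)$. At least one of the two indices is $1$, so Hardy's inequality applies. All these terms are therefore small.

In the exceptional case, the kernel is that of $V$ multiplied by an amplitude $t(p,\xi)$ with $t(0,0)=Z_1-1$. A derivative in $p$ adds an insertion $\Gamma_i$. A derivative in $\xi$ does the same, on one side of $V$ only. In both cases $\rho=1$. Hence
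\[
t(p,p'-p)-t(0,0)\lesssim M^{-1/2}(|p|+|p'|)\ .
\]
By Hardy's inequality, the kernel $(|p|+|p'|)|p-p'|^{-2}$ is bounded from $H^1$ to $H^{-1}$. So this term equals $(Z_1-1)\Gamma_0V$ plus a small term.
\end{proof}

The equation $F_{\rm loc}(z)\Psi=0$ is the eigenvalue equation for the photons in $S_1$ alone, with $\nu$ replaced by $\nu\zeta$, where
\begin{equation}
\zeta=\zeta(S_2,\nu)=\frac{Z_1Z_3}{Z_2Z_2'}\ .
\end{equation}
The next lemma is needed only for the scaling law of the bare mass.

\begin{lem}\label{indep}
There is an $\eps>0$, depending only on $N$, such that $\zeta(S_2,\nu)-\zeta(S_2,1)\lesssim M^{-\eps}$.
\end{lem}

\begin{proof}
Let $Y$ be any of $\partial_\Omega\Sigma_{11}$, $\partial_q\Sigma_{12}$, $\partial_q\Sigma_{21}$ and $\Sigma_{22}/\nu$. Let $Y'$ be any of $\mu^2\G_{11}/\nu$, $\mu\G_{12}$ and $\mu\G_{21}$. Call such a quantity {\it stable} if, for every $0<\eps\le1$, there is an $\eps'>0$ such that replacing $\nu$ by $1$ changes it by $\lesssim M^{-\eps'}$ in the region $\Omega\le M^{-\eps}q^2$. (In this proof the constants may depend on $\eps$.) The region contains $(0,0)$, so it suffices to prove that $Y$ is stable. We use induction on the order.

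First, stability of $Y$ implies that of $Y'$ at the same order. Write $\Sigma_{12}(q,\Omega)=\int_0^1q\cdot\partial_q\Sigma_{12}(sq,\Omega)\,ds$, and treat $s\le M^{-\eps/4}$ separately. This shows that $\Sigma_{12}/|q|$ is stable, and likewise $\Sigma_{21}/|q|$. Let $J=\Lc_0+\Sigma$ and $J'=-J_{22}/\nu$. Then
\[
\G_{11}/\nu=\big(\nu J_{11}+J_{12}J'^{-1}J_{21}\big)^{-1}\ ,\qquad\G_{12}=(\G_{11}/\nu)J_{12}J'^{-1}\ ,
\]
and similarly for $\G_{21}$. For $M\le\Omega\le M^{-\eps}q^2$ we have $J_{11}\lesssim M^{-\eps/2}q^2$ by (\ref{sig}). The claim follows.

Now assume that $Y'$ is stable up to order $\alpha^{n-1}$. Each $Y$ is a sum of skeletons with $d\ge0$ and $\rho=0$. By Lemma~\ref{count}(c) with $R=M^{\eps/4}$, we may restrict the integration to the set where $|k|<R\mu_\ell$ for every photon $k$ over every line $\ell$. On this set $|q|\le CR\mu_\ell$, and so
\[
\Omega_\ell\le M^{-\eps}q^2+NR\mu_\ell\le CM^{-\eps/4}\mu_\ell^2\ .
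\]
Thus all lines lie in a region where the induction hypothesis applies.

Moreover, on this set the left side of (\ref{pair}) is at most $CM^{-\eps/4}$. Hence terms containing a $(22)$-line are $\lesssim M^{-\eps/4}$. The other terms contain exactly $d$ lines of type $(11)$, where $d=1$ for $\Sigma_{22}$ and $d=0$ otherwise. Replacing their lines one at a time, and using Lemma~\ref{count}(a), we find that $Y$ is stable up to order $\alpha^n$.
\end{proof}

Write $\ln\zeta(S_2,1)=\sum_{n\geq1}\zeta_n(S_2)\alpha^n$.

\begin{thm}[{\bf Decoupling}]\label{dec}
There is an $\eps>0$, depending only on $N$, such that the following holds. Assume (\ref{gap}), and let $n\le N$, $|P|\le1/4$ and $1\le s\le2$. Then
\begin{gather*}
b_n(S)-b_n(S_1)\ ,\qquad d_n(P,S)-d_n(P,S_1)\ ,\\
u_n(S)-u_n(S_1)-\zeta_n(S_2)\ ,\qquad\zeta_n(sS_2)-\zeta_n(S_2)
\end{gather*}
are all bounded in modulus by $CQ^CM^{-\eps}$.
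\end{thm}

\begin{proof}
Let $\nu\lesssim1$ have constant term $1$. By Lemma~\ref{local}, both $F$ and $F_{\rm loc}$ are admissible. Their eigenvalue series are $z=E(S,\nu)-\delta$ and $\tilde z=E(S_1,\nu\zeta)$, where $E$ stands for $E^V$ or $E^P$. By Theorem~\ref{ir}, there are a left null vector $\Phi$ of $F(z)$ and a right null vector $\Psi=(\psi,\chi)$ of $F_{\rm loc}(\tilde z)$, both $\lesssim1$ in $\X\otimes\F_{S_1}$.

The equation for $\Psi$ expresses $p^2\psi$ through $V\psi$ and terms of at most first order in $p$. Hence $\Psi\lesssim1$ in $\X_1\otimes\F_{S_1}$ as well. From $\langle\Phi|F(z)\Psi\rangle=0$ we get
\[
(z-\tilde z)\,Z_1\langle\Phi|\Gamma_0\Psi\rangle=\sum_w\langle\Phi|\Rc_w\,w(\av,\eta)\Psi\rangle\lesssim M^{-1/2}\ .
\]
Since $\langle\Phi|\Gamma_0\Psi\rangle=1+O(g)$, it follows that
\begin{equation}\label{key}
E(S,\nu)-\delta-E(S_1,\nu\zeta)\lesssim M^{-1/2}\ .
\end{equation}
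The series $\delta$ and $\zeta$ are the same in the bound and in the free case, and they do not depend on $P$.

Next, $\nu(S)\lesssim1$. Indeed, suppose this is known below order $n$, and apply (\ref{key}) to the truncated series. By Cauchy's estimate and Theorem~\ref{ir} for $S_1$, the coefficient of $\alpha^nP^2$ in $E^P$ is $\lesssim1$. By (\ref{cond}), this coefficient equals $\nu_n(S)$.

We may therefore take $\nu=\nu(S)$ in (\ref{key}). Then $\nu(S)\zeta$ satisfies the mass condition (\ref{cond}) for $S_1$ up to an error $\lesssim M^{-1/2}$ in the coefficient of $P^2$. Solving that condition order by order gives
\[
\nu(S)\,\zeta\big(S_2,\nu(S)\big)-\nu(S_1)\lesssim M^{-1/2}\ .
\]
Insert this into (\ref{key}) and take differences, so that $\delta$ cancels. This proves the bounds for $b_n$ and $d_n$. Taking logarithms instead, and using Lemma~\ref{indep}, proves the bound for $u_n$. Finally, scaling gives $\zeta(sS_2,1)=\zeta(S_2,1/s)$, so the last bound also follows from Lemma~\ref{indep}.
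\end{proof}

\section{Renormalization}\label{ren}

The actual set of photon energies has no gap. But a term of order $\alpha^N$ involves only $N$ photons, and these cannot meet $N+1$ disjoint intervals. This observation allows us to apply Theorem~\ref{dec}.

\begin{thm}[{\bf Renormalized Binding Energy}]\label{main}
For every $\beta Z>0$ and every $n\geq1$, the limit $b_n=\lim_{\Lambda\to\infty}b_n(\Lambda)$ exists and is finite. More precisely, for every $N$ there is an $\eps>0$ such that, with $\alpha$ and $m_0$ as in Theorem~\ref{asym},
\begin{equation}
\E(0)-\E(V)=\frac m2(\beta Z)^2+\sum_{n=1}^N\alpha^n\big(b_n+O(\Lambda^{-\eps})\big)+O(\Lambda^C\alpha^{N+1})\ .
\end{equation}
The coefficients $d_n(P,\Lambda)$ of the dispersion relation converge at the same rate, uniformly for $|P|\le1/4$.
\end{thm}

\begin{proof}
Let $I_0,\dots,I_N$ be disjoint intervals. For $J\subset\{0,\dots,N\}$, put $S_J=S\setminus\bigcup_{i\in J}I_i$. If $n\le N$, then for any $k_1,\dots,k_n$
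\[
\prod_{i=0}^N\Big(1-\mathbf 1\big[\text{no }|k_l|\text{ lies in }I_i\big]\Big)=0\ .
\]
Expanding the product and using (\ref{poly}), we obtain
\begin{equation}\label{ie}
b_n(S)=\sum_{J\ne\emptyset}(-1)^{|J|+1}\,b_n(S_J)\ .
\end{equation}
The same identity holds for $d_n$ and $u_n$.

Let $\Lambda$ be large and $T=(4\Lambda)^{C_1}$. For $1\le t\le4$ put $S^t=[1/T,t\Lambda]$. By (\ref{trunc}), we may replace $b_n(t\Lambda)$ by $b_n(S^t)$, computed with $V_T$, at the cost of an error $O(1/\Lambda)$. Choose
\[
I_i=(L_i,L_{i+1})\ ,\qquad L_i=\Lambda^{\vartheta^{N+1-i}}\ ,
\]
where $\vartheta>0$ is a small constant.

For $J\ne\emptyset$, let $i=\min J$. Then $S^t_J$ satisfies (\ref{gap}) with $Q=L_i$ and $M=L_{i+1}=Q^{1/\vartheta}$. For $\vartheta$ small, the error in Theorem~\ref{dec} is at most $C/L_0$. The lower part of $S_J^t$ is $[1/T,L_i]$, which does not depend on $t$. Hence $b_n(S^t_J)-b_n(S^1_J)=O(1/L_0)$, and (\ref{ie}) gives
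\[
|b_n(t\Lambda)-b_n(\Lambda)|\le C\Lambda^{-\eps}\ ,\qquad\eps=\vartheta^{N+1}\ .
\]
Summing over dyadic values of $\Lambda$ proves convergence at this rate. The same argument applies to $d_n$. It remains to insert the result into Theorem~\ref{asym}.
\end{proof}

By the uniqueness of asymptotic expansions, $\alpha b_1$ is the level shift computed in \cite[Thm.~4]{HS}. We now determine the bare mass.

\begin{thm}[{\bf Mass Renormalization}]\label{mass}
There are numbers $\gamma_n$, $c_n$ and $\eps_n>0$ such that, as a formal power series,
\begin{equation}\label{law}
\ln\frac m{m_0}=\sum_{n\ge1}\alpha^n\Big(\gamma_n\ln\frac\Lambda m+c_n+O(\Lambda^{-\eps_n})\Big)\ ,\qquad\gamma_1=\frac{16}{3\pi}\ .
\end{equation}
In particular, the coefficient of $\alpha^n$ in $m_0$ is a polynomial of degree $n$ in $\ln\Lambda$, up to an error that tends to zero.
\end{thm}

\begin{proof}
The coefficients on the left are the $u_n(\Lambda)$. We keep the notation of the preceding proof and take $s,t\in[1,2]$. Let $U^t_J=S^t_J\cap[L_{i+1},\infty)$ be the upper part of $S_J^t$. By (\ref{ie}) and Theorem~\ref{dec},
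\[
u_n(t\Lambda)-u_n(\Lambda)=\sum_{J\ne\emptyset}(-1)^{|J|+1}\big(\zeta_n(U_J^t)-\zeta_n(U^1_J)\big)+O(\Lambda^{-\eps})\ .
\]
Using the intervals $sI_i$ instead, we get the same formula for $u_n(st\Lambda)-u_n(s\Lambda)$, with the sets $sU^t_J$ and $sU^1_J$ on the right. The last bound of Theorem~\ref{dec} therefore gives
\[
u_n(st\Lambda)-u_n(s\Lambda)=u_n(t\Lambda)-u_n(\Lambda)+O(\Lambda^{-\eps})\ .
\]
Hence $u_n(t\Lambda)-u_n(\Lambda)$ converges at the rate $\Lambda^{-\eps}$, uniformly in $t\in[1,2]$. The limit is continuous in $t$ and additive in $\ln t$, so it equals $\gamma_n\ln t$ for some $\gamma_n$. Another dyadic summation shows that $u_n(\Lambda)-\gamma_n\ln\Lambda$ converges at the same rate.

The value of $\gamma_1$ follows from the first order formula $m/m_0=1+\alpha\big(\frac{16}{3\pi}\ln\Lambda+O(1)\big)$ of \cite[Sect.~3]{HS}.
\end{proof}

\noindent{\bf Remark.}
Expand instead at fixed bare mass, $m/m_0=1+a_1\alpha+a_2\alpha^2+\dots$. Inverting (\ref{law}) to second order, with the help of the explicit formula for $a_1$ in \cite{HS}, gives
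\[
a_2=\frac12\Big(\frac{16}{3\pi}\Big)^2(\ln\Lambda)^2+O(\ln\Lambda)\ .
\]
Our proof applies equally with a fixed infrared cut-off, which is the setting of \cite{HI}. It is thus incompatible with Theorem~B of that paper, which asserts that $a_2$ is of order $-\Lambda^2$. This growth is attributed there to the quadratically divergent self energy of the normal ordered Hamiltonian. In our expansion all such constants are contained in $\delta$, and they cancel against the self energy insertions in each electron line (Lemma~\ref{dress}). We have not traced the discrepancy to a particular step in \cite{HI}.

\section{Fixed Coupling}\label{fixed}

Theorem~\ref{main} allows $\Lambda$ to tend to infinity together with $1/\alpha$, as long as $\Lambda$ is bounded by a small power of $1/\alpha$. It does not say that $\sum_nb_n\alpha^n$ converges. It also does not decide whether the cut-off can be removed at fixed $\alpha>0$, with the mass defined by the exact curvature of $\E_P$ at $P=0$. Both questions remain open.

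For the spinless model the answer to the second question is negative \cite{Fu}, and already the second order of the mass is not logarithmic \cite{HSp}. There is no conflict with our results. The linear form of $\Lc$, and with it Lemma~\ref{count}, depends on the term $\sigma\cdot B$ having exactly the coefficient prescribed by (\ref{ham}). A non-perturbative treatment of the model with spin would have to control large magnetic fields, for which $\sigma\cdot(p+\sqrt\alpha A)$ can have zero modes. The perturbation series does not see these fields.

\end{document}
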